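\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{claim}{Claim}

\def\R{\mathbb{R}} \def\Z{\mathbb{Z}} \def\C{\mathbb{C}}
\def\TT{\mathcal{T}}
\def\vol{\operatorname{Vol}} \def\det{\operatorname{det}}
\def\wti{\widetilde} \def\what{\widehat}

\begin{document}

\title[The $L^2$-Alexander torsion detects fibered classes]{The $L^2$-Alexander torsion of a hyperbolic 3-manifold detects fibered classes and their entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The full $L^2$-Alexander torsion of a 3-manifold $N$ and a class $\phi$ is bounded below by $\max\{1,t\}^{x_N(\phi)}$, where $x_N$ is the Thurston norm. We determine all cases of equality. If $N$ is hyperbolic, equality holds at $t$ precisely when $\phi$ is fibered and $\max\{t,t^{-1}\}$ is at least the square root of the stretch factor. We also decide when the torsion is monic, and we halve the constant in the Kojima--McShane inequality between volume and entropy.
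\end{abstract}

\maketitle

%=====================================================
\section{Introduction}

Dubois, Friedl and L\"uck \cite{DFL16} associated to a 3-manifold $N$ and a class $\phi\in H^1(N;\R)$ a function $\tau^{(2)}(N,\phi)\colon\R^+\to[0,\infty)$, the \emph{full $L^2$-Alexander torsion}, which is defined up to a factor $t^r$. This function is known to determine the volume of $N$ and the Thurston norm of $\phi$. We show that for hyperbolic $N$ it also determines whether $\phi$ is fibered and, if it is, the entropy of the monodromy.

\subsection{The $L^2$-Alexander torsion and the Thurston norm}
By \cite[Theorem~1.6]{DFL16}, unless $N$ is a closed graph manifold, the $L^2$-Alexander torsion with suitable virtually abelian coefficients has degree equal to the Thurston norm $x_N(\phi)$. Friedl--L\"uck \cite{FL19} and Liu \cite{Liu17} proved the same for the full torsion. By \cite[Theorem~1.2]{Liu17} and the symmetry theorem of \cite{DFL15}, the full torsion has a unique representative $\tau_{N,\phi}$ such that
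\begin{equation}\label{equ:normal}
\lim_{t\to0}\tau_{N,\phi}(t)=C(N,\phi)\in[1,\infty),\qquad
\tau_{N,\phi}(t)=t^{x_N(\phi)}\,\tau_{N,\phi}(t^{-1}).
\end{equation}
The number $C(N,\phi)$ is the \emph{leading coefficient}, and the torsion is \emph{monic} if it equals $1$. By L\"uck--Schick \cite{LS99} we have $\tau_{N,\phi}(1)=\exp(\vol(N)/6\pi)$.

The fibered classes of a hyperbolic 3-manifold form a union of open cones on top-dimensional faces of the Thurston norm ball \cite{Th86}. For a primitive integral fibered class $\phi$ let $\lambda(\phi)>1$ be the stretch factor of the monodromy; this number is called the entropy in \cite{DFL16}. By Fried \cite{Fr82b}, $\lambda$ extends continuously to all real fibered classes, with $\lambda(r\phi)=\lambda(\phi)^{1/r}$ for $r>0$. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $N$ be a 3-manifold with hyperbolic JSJ pieces $N_1,\dots,N_m$, let $\phi\in H^1(N;\R)$ and let $t\in\R^+$. Then
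\[
\tau_{N,\phi}(t)\geq\max\{1,t\}^{x_N(\phi)}.
\]
Equality holds if and only if, for every $i$, the class $\phi|_{N_i}$ is fibered and
\[
\max\{t,t^{-1}\}\geq\sqrt{\lambda(\phi|_{N_i})}.
\]
\end{theorem}

The inequality is contained in the work of Friedl--L\"uck and Liu. What is new is the description of equality, in both directions.

\subsection{Fibered classes}
Ben Aribi, Friedl and Herrmann \cite{BFH22} found non-fibered hyperbolic knots with monic torsion. They asked in \cite[Section~1.2]{BFH22} whether the $L^2$-Alexander torsion nevertheless detects fiberedness of hyperbolic 3-manifolds. Duan \cite{Du25} proved such a statement for a finer invariant, the universal $L^2$-torsion. Theorem~\ref{thm:main} answers the original question.

\begin{corollary}\label{cor:fibered}
Let $N$ be hyperbolic. A class $\phi\in H^1(N;\R)$ is fibered if and only if $\tau_{N,\phi}$ takes the value $1$. In that case
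\[
\{t\in\R^+\mid\tau_{N,\phi}(t)=1\}=\big(0,\lambda(\phi)^{-1/2}\big].
\]
\end{corollary}

Hyperbolicity cannot be dropped, since the torsion of a graph manifold depends only on the Thurston norm \cite[Theorem~1.2]{DFL16}.

For fibered classes it was known that $\tau_{N,\phi}(t)=1$ for $t<\lambda(\phi)^{-1}$, see \cite[Theorem~1.3]{DFL16} and, for real classes, \cite[Theorem~5.10]{Du22}. For fibered knots Ben Aribi \cite{BA16} gave another bound and called the optimal threshold the \emph{monomiality limit}. Theorem~\ref{thm:main} computes it. For the figure-eight knot, for instance, it is $\frac{1+\sqrt5}{2}$.

\subsection{Volume and entropy}
Combined with the convexity of the torsion, Corollary~\ref{cor:fibered} gives the following.

\begin{theorem}\label{thm:volume}
Let $N$ be the mapping torus of an orientation preserving pseudo-Anosov homeomorphism, with stretch factor $\lambda$, of a compact connected orientable surface $\Sigma$ with $\chi(\Sigma)<0$. Then
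\[
\vol(N)\leq\frac{3\pi}{2}\,|\chi(\Sigma)|\,\ln\lambda.
\]
\end{theorem}

Kojima and McShane \cite[Theorem~1.1]{KM18} proved this with the constant $3\pi$, using renormalized volume; see also \cite{BB16}. (The constant that \cite{DFL16} quotes from their preprint is not that of the published theorem.)

\subsection{The leading coefficient}
Duan \cite{Du23}, confirming a conjecture from \cite{BFH22}, identified $C(N,\phi)$ with the relative $L^2$-torsion of the complement of a norm-minimizing surface, and with that of the guts of $\phi$. We give a dynamical criterion for this number to be $1$.

\begin{theorem}\label{thm:monic}
Let $N$ be hyperbolic.
\begin{enumerate}
\item If $\phi\in H^1(N;\R)$ lies in the closure of a fibered cone, then $C(N,\phi)=1$ if and only if $\phi$ vanishes on only finitely many primitive closed orbits of the suspension flow of that cone.
\item There are a finite cover $\what N$ of $N$ and a non-zero class $\psi\in H^1(\what N;\Z)$ with $C(\what N,\psi)>1$.
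\end{enumerate}
\end{theorem}

The hypothesis of (1) can always be arranged in a finite cover, and the leading coefficient is multiplicative under finite covers and JSJ decompositions. So (1) decides monicity for every pair $(N,\phi)$. We do not translate the criterion into the topology of the guts. By (2), examples of the kind predicted by \cite[Conjecture~1.7(3)]{BFH22} occur in every hyperbolic commensurability class; for explicit calculations see \cite{Du25}.

\subsection{Outline of the proof}
A Markov partition expresses the torsion as a Fuglede--Kadison determinant $\det(I-T)$, where $T$ is the adjacency operator of a weighted directed graph. We show that this determinant exceeds $1$ exactly when the $\ell^2$-norms of the powers of $T$ grow exponentially. One direction follows from the rapid decay property. For the other we delete edges, in a way that cannot increase the determinant, until we reach an element of the group ring of a free product. Its determinant is known by a theorem of Haagerup and Larsen. The use of subgraphs of a transition graph that are cut out by cohomology classes of finite covers goes back to work of Hadari \cite{Ha20} and Liu \cite{Liu20} on homological eigenvalues.

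Section~\ref{section:graphs} sets up the deletion of edges, and Section~\ref{section:markov} treats the Markov graph. The criterion just described is proved in Section~\ref{section:key}. The theorems above are deduced in Section~\ref{section:proofs}.

\subsection*{Conventions}
A 3-manifold is compact, connected, orientable and irreducible, has infinite fundamental group and empty or toroidal boundary, and is not a solid torus. It is hyperbolic if its interior has a complete hyperbolic metric of finite volume. In a directed graph, a \emph{path} is a directed path, a \emph{loop} is a closed path of positive length, and a \emph{line} is a bi-infinite path. The word \emph{connected} refers to the underlying undirected graph.

%=====================================================
\section{The Fuglede--Kadison determinant of a directed graph}\label{section:graphs}

\subsection{Properties of the Fuglede--Kadison determinant}
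For a square matrix $A$ over $\C[\Gamma]$ we write $\det_\Gamma(A)$ for the regular Fuglede--Kadison determinant. It is multiplicative, and for a block triangular matrix it is the product over the diagonal blocks. It does not change if $\Gamma$ is enlarged, and restriction to a subgroup of index $d$ raises it to the $d$-th power \cite[Theorem~3.14]{Lu02}. It follows that $\det_\Gamma(I-AB)=\det_\Gamma(I-BA)$ for rectangular $A$ and $B$. If $g$ has infinite order, then $\det_\Gamma(1-ag)=\max\{1,|a|\}$.

The determinant is upper semicontinuous in the operator norm \cite[Lemma~3.1]{Liu17}. By Brown \cite{Br86}, the function $\ln\det_\Gamma A(z)$ is subharmonic if $A(z)$ depends polynomially on $z\in\C$. Moreover there is a finite measure $\nu_A$ on the spectrum of $A$, the \emph{Brown measure}, with
\[
\ln\det_\Gamma(I-zA)=\int\ln|1-zw|\,d\nu_A(w)\qquad(z\in\C).
\]

\begin{theorem}[Haagerup--Larsen]\label{thm:hl}
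Let $\Gamma=L*\langle\mu\rangle$ with $\mu$ of infinite order, and let $b\in\C[L]$. If $\|b\|_2>1$, then $\det_\Gamma(1-b\mu)>1$.
\end{theorem}

Indeed, $\mu$ is a Haar unitary which is $*$-free from $b$. By \cite[Section~4]{HL00} the Brown measure of $b\mu$ is therefore rotation invariant, and its support has outer radius $\|b\|_2$. So $\ln\det_\Gamma(1-b\mu)=\int\ln^+|w|\,d\nu_{b\mu}(w)>0$.

\subsection{Weighted graphs}
For a function $h$ on the vertices of a directed graph and an edge $e$ from $y$ to $y'$ we put $dh(e)=h(y')-h(y)$. A \emph{$\Gamma$-graph} is a directed graph $X$ with
\begin{enumerate}
\item a free $\Gamma$-action with finitely many orbits of vertices and edges,
\item $\Gamma$-invariant weights $a_e\in\R\setminus\{0\}$ on the edges, and
\item an integer valued \emph{level function} $\ell$ on the vertices with $d\ell=1$.
\end{enumerate}
The weight $a_p$ of a path $p$ is the product of the weights of its edges. The weighted adjacency operator $T_X$ is given by a square matrix over $\R[\Gamma]$. We put
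\[
\Delta(X)=\det_\Gamma(I-T_X).
\]
Let $M_X$ be the adjacency matrix of the finite graph $\Gamma\backslash X$ with the \emph{squared} weights $a_e^2$, and let $\rho(X)$ be its spectral radius. Passing to a finite index subgroup raises $\Delta(X)$ to a positive power and leaves $\rho(X)$ unchanged.

We call $X$ \emph{irreducible} if it is connected, has an edge, and $\Gamma\backslash X$ is strongly connected. Then $\Gamma$ is finitely generated. Irreducibility persists under passing to a finite index subgroup, because every edge of the new quotient still lies on a loop.

Take a strongly connected component of $\Gamma\backslash X$ that has an edge. A connected component of its preimage, with the action of its stabilizer, is irreducible. We call it a \emph{piece} of $X$. The block triangular form of $T_X$ gives
\begin{equation}\label{equ:pieces}
\Delta(X)=\prod\Delta(Y),\qquad\rho(X)=\max\rho(Y),
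\end{equation}
where $Y$ runs over the pieces up to translation, and $\max\emptyset=0$.

\subsection{Deleting edges}
The second part of the next lemma is a variant of an inequality of Duan \cite[Section~3]{Du23}.

\begin{lemma}\label{lem:delete}
Let $X$ be a $\Gamma$-graph.
\begin{enumerate}
\item We have $\Delta(X)\geq1$, with equality if $T_X$ has spectral radius at most $1$.
\item Let $h$ be a real function on the vertices such that $dh$ is non-negative and $\Gamma$-invariant. Deleting all edges with $dh>0$ does not increase $\Delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
We start with (2). The invariant functions of the form $dh$ are those whose signed sum around every undirected cycle of $X$ vanishes. They form a rational subspace of the space of functions on the edges of $\Gamma\backslash X$. So we can assume that $h$ is integer valued, without changing the zero set of $dh$.

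Let $T(z)$ be the adjacency operator for the weights $z^{dh(e)}a_e$. If $|\zeta|=1$, then $T(\zeta z)$ is conjugate to $T(z)$ by the diagonal unitary operator $\zeta^h$. This conjugation preserves the diagonal entries, and hence the von Neumann trace, of every polynomial in $T(z)$ and $T(z)^*$. Thus the subharmonic function $\ln\det_\Gamma(I-T(z))$ depends only on $|z|$. Its value at $0$ is therefore at most its value at $1$, which proves (2).

For $h=\ell$ we have $T(z)=zT_X$. Averaging over $|z|=1$ gives $\ln\Delta(X)=\int\ln^+|w|\,d\nu_{T_X}(w)$, which proves (1).
\end{proof}

Let $\Gamma$ act on a directed forest $\TT$. We call an equivariant map $X\to\TT$ \emph{monotone} if it sends vertices to vertices and edges to paths, possibly of length zero.

\begin{corollary}\label{cor:delete}
Let $X\to\TT$ be monotone and let $U$ be a $\Gamma$-invariant set of edges of $\TT$. Deleting all edges of $X$ whose image contains an edge of $U$ does not increase $\Delta$.
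\end{corollary}

\begin{proof}
On a forest the indicator function of $U$ has the form $dh$. Pull $h$ back to $X$ and apply Lemma~\ref{lem:delete}(2).
\end{proof}

\subsection{Maps to trees}
A \emph{height function} for a homomorphism $c\colon\Gamma\to\R$ is a function $h$ on the vertices of $X$ with $h(gy)=h(y)+c(g)$ and $dh\geq0$. A loop of $\Gamma\backslash X$ determines a conjugacy class in $\Gamma$. If $c$ is non-negative on all loops, then it has a height function, which can be taken integer valued if $c$ is. To see this, start with any $h_0$ that satisfies the first condition, and subtract at each vertex the least total of $dh_0$ along a path ending there.

The following lemma is the HNN construction of Bieri and Strebel \cite{BS78}, adapted to $X$.

\begin{lemma}\label{lem:tree}
Let $\Gamma$ be finitely presented and let $h$ be an integer valued height function for a non-zero $c\colon\Gamma\to\Z$. There is a monotone map $\pi\colon X\to\TT$ to a directed tree with finitely generated vertex and edge stabilizers, and a function $h_\TT$ on its vertices with
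\[
dh_\TT=1,\qquad h_\TT(gv)=h_\TT(v)+c(g),\qquad h_\TT\circ\pi=h.
\]
If $c$ is onto, then $\TT$ is the Bass--Serre tree of an HNN splitting of $\Gamma$.
\end{lemma}

\begin{proof}
Write $c(\Gamma)=d\Z$ with $d>0$ and pick $\mu$ with $c(\mu)=d$. Choose representatives $y_i$ of the vertex orbits with $0\leq h(y_i)<d$. Each orbit of edges contains an edge from some $y_i$ to some $s\mu^my_j$, with $s\in\ker c$ and $m\geq0$. Choose a finite presentation of $\Gamma$ whose generators are $\mu$ and a finite set $B\subset\ker c$ that contains these elements $s$. For some $r\geq1$ all relators are words in the sets $B_j=\mu^jB\mu^{-j}$ with $|j|\leq r$. Consider the subgroups
\[
V=\langle B_j\mid-r\leq j\leq r\rangle,\qquad A=\langle B_j\mid-r<j\leq r\rangle.
\]
The HNN extension of $V$ along $A\to\mu^{-1}A\mu$ maps onto $\Gamma$, and the presentation provides an inverse.

In the Bass--Serre tree there is an edge from a vertex $v$ to $\mu v$ that is fixed by $A\supset B$. Subdivide every edge into $d$ edges, normalize $h_\TT(v)=0$, and let $\pi(y_i)$ be the point of height $h(y_i)$ between $v$ and $\mu v$. For an edge of $X$ as above, the axis of $\mu$ contains a path from $\pi(y_i)$ to $\mu^m\pi(y_j)$. Its translate by $s$ runs from $\pi(y_i)$ to $\pi(s\mu^my_j)$, as required.
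\end{proof}

%=====================================================
\section{The Markov graph of a fibered 3-manifold}\label{section:markov}
In this section and the next, $N$ is hyperbolic, $G=\pi_1(N)$, and $\theta\colon G\to\Z$ is a primitive fibered class with stretch factor $\lambda$.

\subsection{Definition of the Markov graph}
The interior of $N$ is the mapping torus of a pseudo-Anosov homeomorphism $f$ of a surface $S$, which is a closed surface $\overline S$ with finitely many punctures, possibly none. We extend the suspension flow to $N$ by blowing up the punctures. Let $Z\subset\overline S$ be the non-empty set of singular points and punctures.

We use a Markov partition of the standard kind, see \cite[Section~14.3]{FM12} and \cite{FLP79}. It is given by a union $\partial^u$ of compact initial segments of all unstable separatrices at $Z$, and a similar union $\partial^s$ of stable segments. These satisfy $f^{-1}(\partial^u)\subset\partial^u$ and $f(\partial^s)\subset\partial^s$, and the complement of $\partial^u\cup\partial^s$ consists of finitely many open rectangles.

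Write the universal cover of the interior of $N$ as $\wti S\times\R$, where the flow is vertical and $\wti S\times\Z$ is the preimage of $S$. The group $G$ acts on the space $\wti S$ of flow lines. It also acts on the completion $\what S$ of $\wti S$ in the singular flat metric, which has one extra point for each lift of a puncture. An element $g$ multiplies the two transverse measures by $\lambda^{\pm\theta(g)}$.

The \emph{Markov graph} $X$ has as vertices of level $n$ the lifts of the rectangles to $\wti S\times\{n\}$. We regard them as subsets of $\wti S$. There is an edge from a rectangle of level $n$ to a rectangle of level $n+1$ whenever they intersect. The group $G$ acts freely on $X$, and the level function satisfies $\ell(gy)=\ell(y)+\theta(g)$.

\begin{lemma}\label{lem:unique}
Two vertices of $X$ are joined by at most one path. The graph $G\backslash X$ is finite and strongly connected, and its unweighted adjacency matrix has spectral radius $\lambda$.
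\end{lemma}

\begin{proof}
Let $R_0,\dots,R_n$ be a path. By the Markov property $R_0\cap\dots\cap R_n$ is non-empty, and each of its components is a rectangle that crosses $R_0$ fully in the stable direction and $R_n$ fully in the unstable direction. An unstable segment across $R_0$ and a stable segment across $R_n$ meet in every such rectangle. By the index formula, a non-singular stable leaf and a non-singular unstable leaf of $\wti S$ meet at most once. Hence $R_0\cap\dots\cap R_n$ is connected. Since different paths from $R_0$ to $R_n$ would give disjoint rectangles, the path is unique.

In particular $G\backslash X$ is the usual transition graph of the partition. It is strongly connected because $f$ is topologically transitive. The widths of the rectangles form a positive eigenvector with eigenvalue $\lambda$.
\end{proof}

\subsection{Closed orbits}
A line in $X$ is \emph{periodic} if a non-trivial element of $G$ preserves it. The $G$-orbits of periodic lines correspond to the primitive loops of $G\backslash X$, up to cyclic rotation. We call a periodic line \emph{isolated} if every non-trivial element that preserves it is loxodromic and preserves no other line.

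\begin{lemma}\label{lem:lines}
Up to positive multiples, the loops of $G\backslash X$ and the closed orbits of the flow represent the same conjugacy classes. With finitely many exceptions on either side, the $G$-orbits of periodic lines correspond bijectively to the primitive closed orbits and consist of isolated lines.
\end{lemma}

\begin{proof}
For a line $(R_n)$, the closures of the rectangles $R_{-m}\cap\dots\cap R_m$ shrink to a point $z\in\what S$. Suppose that $\gamma\ne1$ preserves the line. Then $\theta(\gamma)\ne0$ and $\gamma z=z$. There is no second fixed point, since $\gamma$ would preserve the flat geodesic between the two while rescaling both of its transverse measures.

Suppose that $z$ does not lie over $Z$. A periodic orbit of $f$ outside $Z$ misses all separatrices. So $z$ lies in exactly one rectangle of each level, and it determines the line. Hence $\gamma$ preserves no other line. Furthermore $\gamma$ is loxodromic, because a parabolic element fixes a lift of a puncture. Conversely, every periodic orbit outside $Z$ arises in this way.

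If $z$ lies over $Z$, then it is a corner of every $R_n$, and all $R_n$ contain the germ of the same quadrant at $z$. Conversely, each such quadrant determines one line. There are finitely many $G$-orbits of quadrants, and their stabilizers are generated by multiples of the singular orbits and of the closed orbits on $\partial N$.
\end{proof}

In view of Lemma~\ref{lem:lines}, Fried's description of the fibered cone takes the following form. See \cite{Fr82a}, \cite[Expos\'e~14]{FLP79} and, for manifolds with boundary, \cite[Appendix~A]{La19}.

\begin{theorem}[Fried]\label{thm:fried}
Let $H\subset G$ have finite index. A class in $H^1(H;\R)$ lies in the fibered cone containing $\theta|_H$ if and only if it is positive on every loop of $H\backslash X$. It lies in the closure of this cone if and only if it is non-negative on every loop.
\end{theorem}

\subsection{Calculation of the $L^2$-Alexander torsion}

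\begin{proposition}\label{prop:torsion}
Let $\phi$ lie in the closure of the fibered cone of $\theta$, and let $h$ be a height function for $\phi$. There are $G$-invariant signs $\epsilon_e$ with the following property. Let $X_t$ be $X$ with the weights $\epsilon_et^{dh(e)}$, and let $X_0$ be obtained from $X_1$ by deleting the edges with $dh>0$. Then
\[
\tau_{N,\phi}(t)=\Delta(X_t)\quad\text{for }0<t\leq1,\qquad C(N,\phi)=\Delta(X_0).
\]
\end{proposition}

\begin{proof}
Cut $\overline S$ open along $\partial^u$ and collapse each stable arc to a point. The result is a finite graph, the usual invariant train track. It is homotopy equivalent to $\overline S\setminus Z$ and has one edge for each rectangle. The map $f$ induces a cellular self-map, which sends the edge of a rectangle $R$ over the edges of the rectangles crossed by $f(R)$. The mapping torus of this map is homotopy equivalent to the exterior $N^\circ$ of the singular orbits in $N$. The equivalence is simple, since the Whitehead group of $\pi_1(N^\circ)$ vanishes \cite{Wa78}.

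By \cite[Lemma~3.1]{DFL16}, the torsion of $N^\circ$ with coefficients in $G$ is therefore represented by
\[
\det_G(I-A_1(t))\cdot\det_G(I-A_0(t))^{-1}.
\]
Here $A_i(t)$ is the map induced on the lifted $i$-cells of the train track, twisted by $g\mapsto t^{\phi(g)}g$. Up to conjugation by a real diagonal matrix, $A_1(t)$ is $T_{X_t}$. The signs record the directions in which edges are traversed.

The matrix $A_0(t)$ belongs to a graph with exactly one edge leaving each vertex. By \eqref{equ:pieces}, $\det_G(I-A_0(t))$ is a product of factors $\max\{1,t^{\phi(\gamma)}\}$, one for each periodic orbit of vertices of the train track. A periodic vertex is a stable arc that a power of $f$ maps into itself. It contains a periodic point, so $\gamma$ is a positive multiple of a closed orbit. Filling in a singular orbit $\gamma$ divides the torsion by a factor of the same form, by the sum formula \cite[Theorem~3.35]{Lu02} and \cite[Lemma~5.6]{DFL16}. In all cases $\phi(\gamma)\geq0$, so these factors equal $1$ for $t\leq1$.

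Thus some representative of the torsion agrees with $\Delta(X_t)$ on $(0,1]$. Lemma~\ref{lem:delete} gives $\Delta(X_t)\geq\Delta(X_0)\geq1$. Since $T_{X_t}\to T_{X_0}$ in norm, upper semicontinuity shows that $\Delta(X_t)\to\Delta(X_0)$ as $t\to0$. Hence this representative is the one normalized in \eqref{equ:normal}.
\end{proof}

%=====================================================
\section{Determinants of subgraphs of the Markov graph}\label{section:key}
This section is devoted to the following criterion.

\begin{theorem}\label{thm:key}
Let $H\subset G$ be a subgroup. Let $Y\subset X$ be an $H$-invariant subgraph with finite quotient, equipped with arbitrary $H$-invariant non-zero real weights. Then $\Delta(Y)>1$ if and only if $\rho(Y)>1$.
\end{theorem}

\subsection{Fundamental groups of hyperbolic 3-manifolds}
We will need the following facts about $G$. A general reference is \cite{AFW15}.
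\begin{enumerate}
\item[(G1)] There are constants $C,s$ such that $\|b\|\leq C(1+r)^s\|b\|_2$ for every $b\in\C[G]$ supported in the ball of radius $r$ of a word metric. Here $\|b\|$ is the operator norm on $\ell^2(G)$. This is the rapid decay property \cite{Jo90,CR05}.
\item[(G2)] Finitely generated subgroups are finitely presented, by Scott's theorem. Those of infinite index in $\ker\theta$ are geometrically finite \cite{SS90}.
\item[(G3)] Finitely generated subgroups, and products of two such subgroups, are closed in the profinite topology \cite[Theorem~2.2]{MM22}.
\item[(G4)] Some finite index subgroup has first Betti number at least $2$.
\end{enumerate}
The last two facts rest on the work of Agol \cite{Ag13} and Wise \cite{Wi21}.

\subsection{The case $\rho(Y)\leq1$}
The entries of $T_Y^n$ are supported in a ball of radius $O(n)$ in $G$. By Lemma~\ref{lem:unique}, different paths contribute different group elements to a given entry. So the squared $\ell^2$-norms of the entries of $T_Y^n$ are the entries of $M_Y^n$. The operator norm of an element of $\C[H]$ is the same on $\ell^2(H)$ and on $\ell^2(G)$. Hence (G1) shows that $T_Y$ has spectral radius $\sqrt{\rho(Y)}$. If $\rho(Y)\leq1$, then $\Delta(Y)=1$ by Lemma~\ref{lem:delete}(1).

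\subsection{Subgroups of infinite index}

\begin{proposition}\label{prop:infinite}
If $H$ has infinite index in $G$ and $\rho(Y)>1$, then $\Delta(Y)>1$.
\end{proposition}

\begin{proof}
By \eqref{equ:pieces} and Lemma~\ref{lem:delete}(1) we can assume that $Y$ is irreducible. If $H\backslash Y$ is a single cycle of weight $a$, then $|a|>1$ and $\Delta(Y)=|a|$. Otherwise $H\backslash Y$ has infinitely many primitive loops. A path of $G\backslash X$ has at most one lift starting at a given vertex of $H\backslash Y$, so only finitely many of these loops lie over the exceptions in Lemma~\ref{lem:lines}. Thus $Y$ contains an isolated line $\Lambda$ that is preserved by some $\gamma\in H$ with $\theta(\gamma)>0$. Pick a vertex $y$ of $\Lambda$ and shift the levels so that $\ell(y)=0$.

Apply Lemma~\ref{lem:tree} to $H$, $\theta|_H$ and $\ell$. We get a level preserving map $\pi\colon Y\to\TT$, which sends edges to edges. We say that a path of $Y$ lies \emph{over} its image. Let $v=\pi(y)$ and let $V$ be its stabilizer.

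\begin{claim}
After replacing $\gamma$ by a power, the segment $[v,\gamma v]$ has trivial stabilizer, and every path over $[\gamma^{-1}v,\gamma v]$ has midpoint $y$.
\end{claim}

The group $V$ is finitely generated and lies in $\ker\theta$. It has infinite index there, since otherwise $H$ would have finite index in $G$. By (G2) it is geometrically finite. Suppose that a fixed point of the loxodromic element $\gamma$ lies in the limit set of $V$. It is not a parabolic point, so it is a conical limit point. The axis of $\gamma$ then returns infinitely often to a compact part of $V\backslash\mathbb H^3$, and by discreteness of $G$ a non-trivial power of $\gamma$ lies in $V$. This contradicts $\theta(\gamma)>0$.

It follows that the limit sets of $V$ and $\gamma^mV\gamma^{-m}$ are disjoint for large $m$. As $G$ is torsion-free, these groups then intersect trivially. Replacing $\gamma$ by $\gamma^m$ gives the first assertion, which remains true for further powers.

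There are finitely many $H$-orbits of paths of a given length, so now only finitely many paths lie over $[v,\gamma v]$. Form a finite directed graph $\Theta$ with an edge from $y'$ to $\gamma^{-1}y''$ for each such path from $y'$ to $y''$. A loop in $\Theta$ gives a line preserved by a power of $\gamma$, and this line must be $\Lambda$. So every loop in $\Theta$ stays at the vertex $y$. A path over $[\gamma^{-m}v,\gamma^mv]$ gives a path of length $2m$ in $\Theta$. If $m$ exceeds the number of vertices of $\Theta$, then both halves contain loops and thus visit $y$. The part between these visits stays at $y$, so the midpoint is $y$. This proves the claim.

\smallskip
\emph{Choice of a finite index subgroup.}
Put $k=\theta(\gamma)$, $v_\pm=\gamma^{\pm1}v$ and $J=[v_-,v_+]$. Let $V_\pm$ be the stabilizer of $v_\pm$. There is a finite set $E\subset H$ with the following property: if the image of a path of length $2k$ runs from $Hv_-$ to $Hv_+$, then it is an $H$-translate of $[v_-,gv_+]$ for some $g\in E$. By (G3) there is a finite index normal subgroup $K\subset H$ with $E\cap KV_-V_+=E\cap V_-V_+$. We then have:
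\begin{itemize}
\item[$(*)$] If the image of a path of length $2k$ runs from $Kv_-$ to $Kv_+$, then it is an $H$-translate of $J$.
\end{itemize}
Indeed, write the image as $u[v_-,gv_+]$ with $g\in E$. Then $u\in KV_-$ and $ug\in KV_+$. So $g\in KV_-V_+$, hence $g\in V_-V_+$, and $[v_-,gv_+]$ is a $V_-$-translate of $J$.

The graph $K\backslash Y$ is strongly connected and $\rho(Y)>1$. By the Perron--Frobenius theorem, the sum of the squared weights of the paths of length $j$ from $\gamma y$ to $K\gamma^{-1}y$ is unbounded in $j$. So we can fix $n>2k$ such that
\begin{equation}\label{equ:mass}
\sum_p a_p^2>1,
\end{equation}
where $p$ runs over the paths of length $n$ from $y$ to a vertex $gy$ with $g\in K$, whose first $k$ edges lie on $\Lambda$ and whose last $k$ edges lie on $g\Lambda$. We put $\Gamma=K\cap\theta^{-1}(n\Z)$ and view $Y$ as a $\Gamma$-graph from now on.

\smallskip
\emph{The first deletion.}
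Let $Y'$ be the $\Gamma$-graph whose vertices are those of $Y$ of level $\pm k$ mod $n$. It has two kinds of edges, each carrying the weight of the corresponding path. The \emph{junctions} are the paths of length $2k$ that start at level $-k$ mod $n$. The \emph{passages} are the paths of length $n-2k$ that start at level $k$ mod $n$. Write $P$ and $Q$ for the corresponding blocks of $T_{Y'}$. The matrix $T_Y$ is block cyclic with respect to the levels mod $n$, and block elimination gives
\[
\Delta(Y)=\det_\Gamma(I-PQ)=\Delta(Y').
\]
The map $\pi$ induces a monotone map $Y'\to\TT$. Let $U$ consist of the edges of $\TT$ that leave a vertex of level $-k$ mod $n$ outside $\Gamma v_-$, or that enter a vertex of level $k$ mod $n$ outside $\Gamma v_+$. We apply Corollary~\ref{cor:delete}. All passages remain, and so do all junctions over $\Gamma J$. By $(*)$ every remaining junction lies over an $H$-translate of $J$.

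\smallskip
\emph{The second deletion.}
We define a directed graph $\TT'$. Its vertices are the components of the part of $\TT$ with levels in $[k,n-k]+n\Z$. Its edges are the segments $uJ$ with $u\in H$ and $\theta(u)\in n\Z$. Each of these joins the components that contain its endpoints.

\begin{claim}
The graph $\TT'$ is a forest.
\end{claim}

Both halves of $J$ have trivial stabilizer. So two different translates of $J$ with the same initial vertex, or with the same terminal vertex, share fewer than $k$ edges. Suppose that $\TT'$ contains an embedded undirected cycle. Joining its segments by geodesics inside the components, we get a closed edge path in $\TT$. The geodesics share no edge with the segments. So backtracking occurs only between consecutive segments with a common endpoint, and cancelling it removes fewer than $k$ edges from that end of each. Every segment has $2k$ edges, so we are left with a non-trivial closed edge path without backtracking. This is impossible in a tree, and the claim follows.

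What remains of $Y'$ maps monotonely to $\TT'$, with passages going to vertices and junctions going to edges. By Corollary~\ref{cor:delete} we can delete all junctions that do not lie over $\Gamma J$ without increasing $\Delta$. Let $P'$ be the block of the surviving junctions.

\smallskip
\emph{The remaining operator.}
By the first claim, a junction over $gJ$ consists of an arbitrary path over $g[v_-,v]$ that ends at $gy$, followed by an arbitrary path over $g[v,v_+]$ that starts at $gy$. So $P'=P_-P_+$ for a column $P_-$ and a row $P_+$ over $\R[\Gamma]$. Therefore
\[
\Delta(Y)\geq\det_\Gamma(I-P_-P_+Q)=\det_\Gamma(1-P_+QP_-).
\]
We have $P_+QP_-=\sum_pa_pg_p$. The sum is over the paths $p$ of length $n$ from $y$ to a vertex $g_py$ with $g_p\in\Gamma$, whose image begins with $[v,v_+]$ and ends with $g_p[v_-,v]$. These include the paths in \eqref{equ:mass}. By Lemma~\ref{lem:unique} the elements $g_p$ are distinct, so $\|P_+QP_-\|_2>1$.

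Let $W_\pm$ be the vertex of $\TT'$ containing $v_\pm$, and let $L\subset\Gamma$ be the stabilizer of $W_+$. The middle part of $p$ shows that $g_pW_-=W_+$. Let $\mu$ be one of the $g_p$. Then all $g_p$ lie in $L\mu$, so $P_+QP_-=b\mu$ with $b\in\R[L]$ and $\|b\|_2>1$.

The edge $J$ of $\TT'$ joins $\mu^{-1}W_+$ to $W_+$. Hence its translates under $\langle L,\mu\rangle$ form a connected subgraph of $\TT'$, that is, a tree. The action on this tree has one orbit of vertices, with stabilizer $L$, and one orbit of edges, with trivial stabilizer. By Bass--Serre theory $\langle L,\mu\rangle=L*\langle\mu\rangle$. Theorem~\ref{thm:hl} now gives $\det_\Gamma(1-b\mu)>1$.
\end{proof}

\subsection{Subgroups of finite index}
We reduce this case to the previous one by a deletion that loses little of the growth.

\begin{proposition}\label{prop:finite}
Suppose that $H$ has finite index in $G$ and that $\rho(Y)>1$. There are a finite index subgroup $H_1\subset H$, a non-zero $\psi\colon H_1\to\Z$ and a height function for $\psi$ on $Y$ with the following property. The $H_1$-graph obtained by deleting the edges along which the height increases has a piece $Y_1$ with $\rho(Y_1)>1$ whose stabilizer has infinite index in $G$.
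\end{proposition}

\begin{proof}
By (G4) we can assume that $b_1(H)\geq2$. The boundary of the fibered cone of $\theta|_H$ then contains a primitive integral class $c$. It is not fibered, and by Theorem~\ref{thm:fried} it has an integer valued height function. Lemma~\ref{lem:tree} provides an HNN splitting of $H$, with vertex group $V$, edge group $A$ and stable letter $\mu$, and a monotone map $\pi\colon Y\to\TT$. Choose $r\geq1$ such that edges map to paths of length at most $r$.

We have $A\ne V$. Otherwise $\mu^{-1}V\mu\subset V$. These two groups then have the same image in every finite quotient, so they are equal by (G3). Thus $\ker c=V$ would be finitely generated, and $c$ would be fibered by Stallings' theorem.

By (G3) there is a finite index normal subgroup $K\subset H$ with $KA\ne KV$. The connected graph $K\backslash\TT$ has $[H:KV]$ vertices and $q=[H:KA]\geq2[H:KV]$ edges. Hence we can pick two edges $\alpha,\beta$ outside a spanning tree. By first intersecting $K$ with $c^{-1}(m\Z)$ for large $m$ we can make $q$ so large that $\varepsilon=4r/q$ satisfies $2^\varepsilon<\rho(Y)$.

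For a path $p$ in $K\backslash Y$ let $w(p)$ be the positive word that lists the occurrences of $\alpha$ and $\beta$ along its image in $K\backslash\TT$. By the Perron--Frobenius theorem there are infinitely many $n$ for which the squared weights of the based loops of length $n$ in $K\backslash Y$ add up to at least $\frac12\rho(Y)^n$. The group $H/K$ permutes these loops and preserves their weights. It also permutes the edges of $K\backslash\TT$ transitively. So the average length of $w(p)$, weighted by $a_p^2$, is at most $2rn/q=\varepsilon n/2$. The loops with $|w(p)|\leq\varepsilon n$ therefore contribute at least $\frac14\rho(Y)^n$.

There are at most $2^{\varepsilon n+1}$ positive words of length at most $\varepsilon n$. Taking $n$ large, we find a vertex $y$ of $Y$ and a word $w$ such that
\begin{equation}\label{equ:word}
\sum_pa_p^2>1,
\end{equation}
where $p$ runs over the loops of length $n$ at $Ky$ with $w(p)=w$.

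Let $F$ be the free group on $\alpha,\beta$. Reading $\alpha^{\pm1},\beta^{\pm1}$ along edge paths from $\pi(y)$ defines an epimorphism $\kappa\colon K\to F$. It also defines a $\kappa$-equivariant monotone map from $Y$ to the Cayley tree of $F$ that sends $y$ to $1$. There is a connected finite cover $\Omega$ of the two-petal rose in which $w$ lifts to an embedded circle $\omega$ through the base point. To construct it, start with the circle that spells $w$, and extend the partial permutations $\alpha,\beta$ of its vertices to permutations. If $w$ is empty, we take the rose itself and let $\omega$ be its vertex.

Put $H_1=\kappa^{-1}(\pi_1(\Omega))$. Counting, with signs, the edges of the Cayley tree that do not lie over $\omega$ defines a homomorphism $\psi\colon H_1\to\Z$ and a height function for it on $Y$. We have $\psi\ne0$, because $\Omega$ has a loop through an edge outside $\omega$. The loops in \eqref{equ:word} lift to loops at $H_1y$ along which the height is constant. So after the deletion $y$ lies in a piece $Y_1$ with $\rho(Y_1)>1$. The image of $Y_1$ lies in one component of the preimage of $\omega$. Hence $\kappa$ maps the stabilizer of $Y_1$ into $\langle w\rangle$, which has infinite index in $F$.
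\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:key}]
It remains to treat the case that $H$ has finite index and $\rho(Y)>1$. Take $H_1$ and $Y_1$ from Proposition~\ref{prop:finite}. By Lemma~\ref{lem:delete}, \eqref{equ:pieces} and Proposition~\ref{prop:infinite} we have $\Delta(Y)^{[H:H_1]}\geq\Delta(Y_1)>1$.
\end{proof}

%=====================================================
\section{Proofs of the main results}\label{section:proofs}

\subsection{The proof of Theorem~\ref{thm:main}}
The torsion is multiplicative over the JSJ pieces \cite[Theorem~5.5]{DFL16}, and the Thurston norm is additive over them \cite[Proposition~3.5]{EN85}. For graph manifolds equality holds for all $t$, by \cite[Theorems~1.1 and~1.2]{DFL16}. We can therefore assume that $N$ is hyperbolic. By \eqref{equ:normal} we can also assume that $t\leq1$.

First suppose that $\phi$ is not fibered. By the virtual fibering theorem \cite{Ag08,Ag13,Wi21}, in the form stated in \cite[Section~10.1]{DFL16}, its pull-back to some finite cover lies in the closure of a fibered cone. The pull-back is again not fibered, and passing to the cover raises the torsion to a positive power \cite[Lemma~5.3]{DFL16}. So we can assume that Proposition~\ref{prop:torsion} applies to $(N,\phi)$.

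By Theorem~\ref{thm:fried} the class $\phi$ vanishes on a loop of $G\backslash X$. All edges of this loop have weight $\pm1$ in $X_t$. The graph $G\backslash X$ is strongly connected, and it is not a single cycle since $\lambda>1$. Strict monotonicity of the Perron--Frobenius eigenvalue gives $\rho(X_t)>1$. By Theorem~\ref{thm:key} we get $\tau_{N,\phi}(t)>1$ for all $t\leq1$.

Now suppose that $\phi$ is fibered. We construct $X$ from a primitive integral class $\theta$ in its cone. By Theorem~\ref{thm:fried} the graph $G\backslash X_0$ has no loops. So $\rho(X_t)$ increases strictly from $0$ to $\lambda(\theta)$ as $t$ goes from $0$ to $1$. It equals $1$ at a unique point $t(\phi)\in(0,1)$, which depends continuously on $\phi$. By Proposition~\ref{prop:torsion}, Lemma~\ref{lem:delete}(1) and Theorem~\ref{thm:key} we have $\tau_{N,\phi}(t)\geq1$, with equality if and only if $t\leq t(\phi)$. In particular $t(\phi)$ does not depend on the choice of $\theta$.

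If $\phi$ is primitive integral, we can take $\theta=\phi$ and $h=\ell$. Then $\rho(X_t)=t^2\lambda(\phi)$ by Lemma~\ref{lem:unique}, and thus
\[
t(\phi)=\lambda(\phi)^{-1/2}.
\]
Replacing $\phi$ by $r\phi$ with $r>0$ raises both sides to the power $1/r$. So the formula holds for all rational classes in the cone, and by continuity for all real ones. \qed

\subsection{The proof of Theorem~\ref{thm:volume}}
Let $\theta$ be the class of the fibration and put $x=x_N(\theta)=|\chi(\Sigma)|$. The surface $\Sigma$ is homotopy equivalent to a complex with one vertex and at most one 2-cell. As in \cite[Section~8.3]{DFL16}, the chain complex of the mapping torus gives
\[
\tau_{N,\theta}(t)\cdot\max\{1,t\}^\delta=\det_G(I-tA).
\]
Here $\delta\in\{1,2\}$, and $A$ is a matrix over $\Z[G]$ supported on $\theta^{-1}(1)$. The function
\[
u(s)=\ln\det_G(I-e^sA)-\tfrac12(x+\delta)s
\]
is convex by \cite[Theorem~5.1]{Liu17} and even by \eqref{equ:normal}. So it has its minimum at $0$. Using \cite{LS99} and Theorem~\ref{thm:main} we obtain
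\[
\frac{\vol(N)}{6\pi}=u(0)\leq u\big(-\tfrac12\ln\lambda\big)=\frac{x+\delta}{4}\ln\lambda.
\]
The monodromy lifts to characteristic covers of $\Sigma$ of arbitrarily large degree $d$. This multiplies $\vol(N)$ and $x$ by $d$ and does not change $\lambda$. Hence $\vol(N)/6\pi\leq\frac14(x+2/d)\ln\lambda$, and we let $d\to\infty$. \qed

\subsection{The proof of Theorem~\ref{thm:monic}}
(1) By Proposition~\ref{prop:torsion} and Theorem~\ref{thm:key} we have $C(N,\phi)>1$ if and only if $\rho(X_0)>1$. All weights of $X_0$ are $\pm1$. So $\rho(X_0)>1$ if and only if $G\backslash X_0$ has infinitely many primitive loops. The loops of $G\backslash X_0$ are exactly the loops of $G\backslash X$ on which $\phi$ vanishes. The statement now follows from Lemma~\ref{lem:lines}.

(2) After passing to a finite cover we can assume that $N$ is fibered. Apply Proposition~\ref{prop:finite} to $H=G$ and $Y=X$, with all weights equal to $1$. This is possible because $\rho(X)=\lambda>1$. Let $\what N$ be the cover corresponding to $H_1$. The non-zero class $\psi$ has a height function, so it lies in the closure of a fibered cone by Theorem~\ref{thm:fried}. It vanishes on all loops of the quotient of $Y_1$. Since $\rho(Y_1)>1$, infinitely many of these are primitive. By Lemma~\ref{lem:lines} and part (1) we get $C(\what N,\psi)>1$. \qed

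%=====================================================
\begin{thebibliography}{BFH22}

\bibitem[Ag08]{Ag08} I. Agol, \emph{Criteria for virtual fibering}, J. Topol. 1 (2008), 269--284.

\bibitem[Ag13]{Ag13} I. Agol, \emph{The virtual Haken conjecture}, with an appendix by I. Agol, D. Groves and J. Manning, Doc. Math. 18 (2013), 1045--1087.

\bibitem[AFW15]{AFW15} M. Aschenbrenner, S. Friedl and H. Wilton, \emph{3-manifold groups}, European Mathematical Society, 2015.

\bibitem[BA16]{BA16} F. Ben Aribi, \emph{The $L^2$-Alexander invariant is stronger than the genus and the simplicial volume}, arXiv:1606.07003.

\bibitem[BFH22]{BFH22} F. Ben Aribi, S. Friedl and G. Herrmann, \emph{The leading coefficient of the $L^2$-Alexander torsion}, Ann. Inst. Fourier 72 (2022), arXiv:1806.10965.

\bibitem[BS78]{BS78} R. Bieri and R. Strebel, \emph{Almost finitely presented soluble groups}, Comment. Math. Helv. 53 (1978), 258--278.

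\bibitem[BB16]{BB16} J. Brock and K. Bromberg, \emph{Inflexibility, Weil--Petersson distance, and volumes of fibered 3-manifolds}, Math. Res. Lett. 23 (2016), 649--674.

\bibitem[Br86]{Br86} L. G. Brown, \emph{Lidskii's theorem in the type II case}, Geometric methods in operator algebras (Kyoto, 1983), Pitman Res. Notes Math. Ser. 123 (1986), 1--35.

\bibitem[CR05]{CR05} I. Chatterji and K. Ruane, \emph{Some geometric groups with rapid decay}, Geom. Funct. Anal. 15 (2005), 311--339.

\bibitem[Du22]{Du22} J. Duan, \emph{On the positivity of twisted $L^2$-torsion for 3-manifolds}, arXiv:2209.10145.

\bibitem[Du23]{Du23} J. Duan, \emph{Guts determine the leading coefficients of $L^2$-Alexander torsions}, arXiv:2311.04115.

\bibitem[Du25]{Du25} J. Duan, \emph{Universal $L^2$-torsion and sutured decomposition for 3-manifolds}, arXiv:2512.01305.

\bibitem[DFL15]{DFL15} J. Dubois, S. Friedl and W. L\"uck, \emph{The $L^2$-Alexander torsion is symmetric}, Algebr. Geom. Topol. 15 (2015), 3599--3612.

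\bibitem[DFL16]{DFL16} J. Dubois, S. Friedl and W. L\"uck, \emph{The $L^2$-Alexander torsion of 3-manifolds}, J. Topol. 9 (2016), 889--926, arXiv:1410.6918.

\bibitem[EN85]{EN85} D. Eisenbud and W. Neumann, \emph{Three-dimensional link theory and invariants of plane curve singularities}, Ann. of Math. Stud. 110, 1985.

\bibitem[FM12]{FM12} B. Farb and D. Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.

\bibitem[FLP79]{FLP79} A. Fathi, F. Laudenbach and V. Po\'enaru, \emph{Travaux de Thurston sur les surfaces}, Ast\'erisque 66--67 (1979).

\bibitem[Fr82a]{Fr82a} D. Fried, \emph{The geometry of cross sections to flows}, Topology 21 (1982), 353--371.

\bibitem[Fr82b]{Fr82b} D. Fried, \emph{Flow equivalence, hyperbolic systems and a new zeta function for flows}, Comment. Math. Helv. 57 (1982), 237--259.

\bibitem[FL19]{FL19} S. Friedl and W. L\"uck, \emph{The $L^2$-torsion function and the Thurston norm of 3-manifolds}, Comment. Math. Helv. 94 (2019), 21--52.

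\bibitem[HL00]{HL00} U. Haagerup and F. Larsen, \emph{Brown's spectral distribution measure for $R$-diagonal elements in finite von Neumann algebras}, J. Funct. Anal. 176 (2000), 331--367.

\bibitem[Ha20]{Ha20} A. Hadari, \emph{Homological eigenvalues of lifts of pseudo-Anosov mapping classes to finite covers}, Geom. Topol. 24 (2020), 1717--1750.

\bibitem[Jo90]{Jo90} P. Jolissaint, \emph{Rapidly decreasing functions in reduced $C^*$-algebras of groups}, Trans. Amer. Math. Soc. 317 (1990), 167--196.

\bibitem[KM18]{KM18} S. Kojima and G. McShane, \emph{Normalized entropy versus volume for pseudo-Anosovs}, Geom. Topol. 22 (2018), 2403--2426.

\bibitem[La19]{La19} M. Landry, \emph{Stable loops and almost transverse surfaces}, arXiv:1903.08709.

\bibitem[Liu17]{Liu17} Y. Liu, \emph{Degree of $L^2$-Alexander torsion for 3-manifolds}, Invent. Math. 207 (2017), 981--1030.

\bibitem[Liu20]{Liu20} Y. Liu, \emph{Virtual homological spectral radii for automorphisms of surfaces}, J. Amer. Math. Soc. 33 (2020), 1167--1227.

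\bibitem[L\"u02]{Lu02} W. L\"uck, \emph{$L^2$-invariants: theory and applications to geometry and $K$-theory}, Springer, 2002.

\bibitem[LS99]{LS99} W. L\"uck and T. Schick, \emph{$L^2$-torsion of hyperbolic manifolds of finite volume}, Geom. Funct. Anal. 9 (1999), 518--567.

\bibitem[MM22]{MM22} A. Minasyan and L. Mineh, \emph{Quasiconvexity of virtual joins and separability of products in relatively hyperbolic groups}, arXiv:2207.03362.

\bibitem[SS90]{SS90} G. P. Scott and G. A. Swarup, \emph{Geometric finiteness of certain Kleinian groups}, Proc. Amer. Math. Soc. 109 (1990), 765--768.

\bibitem[Th86]{Th86} W. P. Thurston, \emph{A norm for the homology of 3-manifolds}, Mem. Amer. Math. Soc. 339 (1986), 99--130.

\bibitem[Wa78]{Wa78} F. Waldhausen, \emph{Algebraic $K$-theory of generalized free products}, Ann. of Math. 108 (1978), 135--256.

\bibitem[Wi21]{Wi21} D. Wise, \emph{The structure of groups with a quasiconvex hierarchy}, Ann. of Math. Stud. 209, 2021.

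\end{thebibliography}
\end{document}
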